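# An ordered Freiheitssatz: equations over right-orderable groups and their extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a one-relator product of right-orderable groups is right-orderable if the relator is neither a proper power nor conjugate into a factor. Moreover, every right order of a factor extends to it. The main result strengthens

- the Klyachko–Mikheenko theorem on equations over groups, in which "locally indicable" is replaced by "right-orderable";
- the Chen–Lodha Freiheitssatz and the González–Mittal–Wood theorem on the absence of torsion in such products.

## 0. Introduction

Let $G$ be a group and let $F$ be the free group on a set of unknowns. An equation $w=1$, where $w\in G*F$, is *solvable over* $G$ if it has a solution in a group containing $G$. Equivalently, the natural map $G\to(G*F)/\langle\!\langle w\rangle\!\rangle$ is injective. The word $w$ is *exotic* if it is conjugate into $G$.

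Magnus's Freiheitssatz [Mag30] has a classical generalisation to *locally indicable* groups, that is, groups in which each nontrivial finitely generated subgroup maps onto $\mathbb Z$.

**Brodskii–Howie–Short theorem** [B84], [How81], [How82], [Sh81]. *Let $C$ and $D$ be locally indicable, and let $w\in C*D$ be conjugate into neither factor. Then both factors embed in $(C*D)/\langle\!\langle w\rangle\!\rangle$. If $w$ is not a proper power, this quotient is locally indicable.*

Another line of results starts with Gerstenhaber and Rothaus [GR62] and continues in [P08] and [NT22]. It concerns *GR-groups*, over which all nonsingular systems are solvable (see Section 1). Klyachko and Mikheenko joined the two lines.

**Klyachko–Mikheenko theorem** [KM23]. *Let $A$ be a normal GR-subgroup of $G$ with $G/A$ locally indicable. If the image of $w\in G*F$ in $(G/A)*F$ is not exotic, then $w=1$ is solvable over $G$.*

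Both lines have advanced since. According to the preprint [OAI26], all groups are GR-groups, so local indicability is the only remaining restriction on the groups in this theorem. Part of the Brodskii–Howie–Short theorem has also been carried over to the larger class of right-orderable groups.

**Chen–Lodha theorem** [CL25]. *Let $C$ and $D$ be right-orderable, and let $w\in C*D$ be conjugate into neither factor. Then both factors embed in $(C*D)/\langle\!\langle w\rangle\!\rangle$.*

**González–Mittal–Wood theorem** [GMW26]. *If, in addition, $w$ is not a proper power, then this quotient is torsion-free.*

These two theorems do not keep the quotient in the class of the factors, so they cannot be iterated. We show that the quotient does stay in the class, and we extend the Klyachko–Mikheenko theorem accordingly.

**Freiheitssatz.** *Let $C$ and $D$ be right-orderable groups, let $K$ be any group, and let $w\in C*D*K$. Suppose that the image of $w$ in $C*D$ is conjugate into neither $C$ nor $D$. Then:*

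1. *the groups $C*K$ and $D*K$ embed naturally in $(C*D*K)/\langle\!\langle w\rangle\!\rangle$;*
2. *if $K=\{1\}$ and $w$ is not a proper power, then every right order on $C$, and likewise every right order on $D$, extends to a right order on $(C*D)/\langle\!\langle w\rangle\!\rangle$.*

This contains several earlier results:

- for locally indicable $C$ and $D$, the first assertion gives the Freiheitssatz of [KM23];
- for $K=\{1\}$, it is the Chen–Lodha theorem;
- the second assertion implies the González–Mittal–Wood theorem;
- for $w=cd$, it gives the right-orderability of amalgams over a cyclic subgroup, due to Bludov and Glass [BG09].

The main theorem is stated in Section 2. One would like to weaken "right-orderable" to "torsion-free" in the solvability statement. That would include Levin's conjecture [Le62], and we neither prove nor disprove it.

The Magnus induction is unavailable here, because our groups need not map onto $\mathbb Z$. We construct the unknown as an automorphism of a linearly ordered set, on larger and larger segments. Occurrences of the unknown that fall in the part already constructed are treated as coefficients, which permits induction on the number of occurrences. This is done in Sections 3 and 4, and the main theorem follows in Section 5. The last section proves an auxiliary fact by the stacking method of [LW17] and [CL25].

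## 1. Right-orderable groups and GR-groups

A *right order* on a group is a linear order invariant under right multiplication. Right-orderability and left-orderability are equivalent. We use the following standard facts (see [DNR14]).

- The integral group ring of a right-orderable group has no zero divisors.
- A free product of right-orderable groups is right-orderable. Any right order of a factor extends to the product: combine it lexicographically with a right order on the kernel of the retraction onto this factor.

Locally indicable groups are right-orderable [BH72]. The converse is far from true, since there are finitely generated simple right-orderable groups [HL19].

A system of equations is *nonsingular* if the rows of its exponent-sum matrix are linearly independent. Following [KM23], we call $A$ a *GR-group* if every nonsingular system over $A$ is solvable over $A$. It suffices to consider finite systems, because any consequence of a system follows from finitely many of its equations. Finite and, more generally, hyperlinear groups are GR-groups [GR62], [P08].

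**Theorem on nonsingular systems** [OAI26, Theorem 1.1]. *Every finite nonsingular system over any group is solvable over that group.*

This recent result is needed only to allow arbitrary groups $K$ above and $A$ below. Without it, our proofs apply whenever $A$ is a GR-group and free products of copies of $K$ are GR-groups, exactly as in [KM23]. The assertions about orders do not depend on it.

The next lemma is a form of the lifting argument of [NT22] and [KM23]. Let $\pi\colon G*F\to H$ be a homomorphism and let $t$ be one of the unknowns. The *Fox derivative* $\partial\colon G*F\to\mathbb Z[H]$ vanishes on $G$ and on the other unknowns, and it satisfies
$$\partial t=1,\qquad \partial(ab)=\partial a+\pi(a)\,\partial b .$$

**Lemma 1.** *Let $A$ be a normal GR-subgroup of $G$, let $H\supseteq G/A$, and let $\pi\colon G*F\to H$ extend the quotient map $G\to G/A$. Suppose that $\pi(w)=1$ and that $\rho\,\partial w\ne0$ for every nonzero $\rho\in\mathbb Z[H]$. Then $w=1$ is solvable over $G$.*

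**Proof.** The unrestricted wreath product $A\operatorname{Wr}H$ consists of pairs $(f,g)$, where $f\colon H\to A$ and $g\in H$, with multiplication
$$(f,g)(f',g')=\bigl(h\mapsto f(h)f'(hg),\ gg'\bigr).$$
The Kaloujnine–Krasner theorem [KK51] gives embeddings $G\subseteq A\operatorname{Wr}(G/A)\subseteq A\operatorname{Wr}H$ compatible with the projections to $H$.

Substitute $(h\mapsto x_h,\ \pi(t))$ for $t$, where the $x_h$ are new unknowns. Substitute $(1,\pi(y))$ for each other unknown $y$. Then $w=1$ becomes a system over $A$ with one equation for each $h\in H$. The exponent-sum row of the $h$th equation, viewed as an element of $\mathbb Z[H]$, is $h\,\partial w$.

The system is therefore nonsingular, and it has a solution in a group $A'\supseteq A$. Hence $w=1$ has a solution in $A'\operatorname{Wr}H\supseteq G$. ∎

## 2. Main result

For $A\trianglelefteq G$, the image of $w\in G*F$ in $(G/A)*F$ is called the *$G/A$-content* of $w$ [KM23].

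**Main theorem.** *Let $A$ be a normal subgroup of $G$, and let $Q=G/A$ be right-ordered. Suppose that the $Q$-content of $w\in G*F$ is not exotic. Write it as $v^k$, where $k\ge1$ and $v$ is not a proper power. Then:*

**(a)** *$Q$ embeds naturally in $H=(Q*F)/\langle\!\langle v\rangle\!\rangle$, and the order of $Q$ extends to a right order on $H$;*

**(b)** *the equation $w=1$ is solvable over $G$.*

The solution group $(G*F)/\langle\!\langle w\rangle\!\rangle$ maps onto the right-ordered group $H$, and the kernel meets $G$ in $A$. So the theorem can be applied to this group again.

To deduce the Freiheitssatz, we use the substitution from [KM23]. Put $G=C*D*K$ and $A=\langle\!\langle K\rangle\!\rangle$. Give $Q=C*D$ a right order extending a prescribed right order of $D$. Let $\varphi$ be the automorphism of $G*\langle t\rangle$ that conjugates $C$ by $t$ and fixes $D$, $K$ and $t$. It induces an isomorphism
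$$\bigl(G/\langle\!\langle w\rangle\!\rangle\bigr)*\langle t\rangle\ \cong\ (G*\langle t\rangle)/\langle\!\langle\varphi(w)\rangle\!\rangle$$
compatible with the natural maps from $D*K$.

The $Q$-content of $\varphi(w)$ is not exotic, so $D*K$ embeds by (b). If $K=\{1\}$ and $w$ is not a proper power, then neither is $\varphi(w)$, and the order of $D$ extends by (a). Interchanging $C$ and $D$ completes the deduction.

**Corollary 1.** *Every right-ordered group embeds, preserving the order, in a right-ordered group $R$ such that every non-exotic equation over $R$ has a solution in $R$.*

Indeed, a non-exotic word remains non-exotic over any larger group. So we can apply (a) transfinitely to solve all non-exotic equations over the given group, and then repeat this countably many times. For equations of the special form $u=g$ with $1\ne u\in F$, compare [AH94].

Taking $Q$ free in (a) gives the following.

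**Corollary 2.** *Every right order on a Magnus subgroup of a torsion-free one-relator group extends to a right order on the whole group.*

For an example where (b) goes beyond the theorems quoted in the introduction, take $G=Q\times A$, with $Q$ finitely generated, simple and right-orderable, and $A$ finite and nontrivial. This group is not right-orderable and has no nontrivial locally indicable quotient.

The condition on the content cannot be dropped, as the equation $a=1$ with $1\neq a\in A$ shows. Nor can torsion be allowed in $Q$. If $q\ne1$ has finite order, then $t^{-1}qt=qa$ is unsolvable over $Q\times\langle a\rangle_\infty$, although its $Q$-content is not exotic. The remaining case is open.

**Question.** Does (b) hold for every torsion-free $Q$?

## 3. Loops and coloured chains

A *chain* is a linearly ordered set. Groups act on the right, and actions on chains preserve the order.

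### Loops

Consider a word of *length* $n\ge1$ over a group $\Gamma$:
$$w=t^{\varepsilon_1}c_1\cdots t^{\varepsilon_n}c_n,\qquad c_i\in\Gamma,\quad\varepsilon_i=\pm1. \tag{1}$$
Indices are taken modulo $n$. The coefficient $c_i$ is *critical* if $\varepsilon_i\ne\varepsilon_{i+1}$. Let $w_i$ be the prefix of $w$ ending just before the $i$th occurrence of $t$ if $\varepsilon_i=1$, and just after it if $\varepsilon_i=-1$.

Let $(x_1,y_1),\dots,(x_n,y_n)$ be pairs of elements of a $\Gamma$-set. If $\varepsilon_i=1$, call $x_i$ the *entry* and $y_i$ the *exit* of the $i$th pair. If $\varepsilon_i=-1$, interchange these names.

- The sequence is a *loop* of $w$ if each $c_i$ takes the exit of the $i$th pair to the entry of the next.
- It is an *$s$-loop*, for a bijection $s$, if also $y_i=x_is$ for all $i$. Thus $s$-loops correspond to fixed points $p$ of $w(s)$, through $x_i=p\,w_i(s)$.
- A pair $(x,y)$ is *invariant* if the constant sequence $(x,y),\dots,(x,y)$ is a loop.

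We also apply these terms to subsets and partitions of a $\Gamma$-set. Inverting or cyclically permuting $w$ only renumbers the pairs of its loops.

For a nonempty set $S$ of indices and $s\in\Gamma$, substitute $s$ for $t$ at all positions outside $S$. After a cyclic permutation we get a word $w_{S,s}$ of length $|S|$. Its loops are precisely the restrictions to $S$ of those loops of $w$ that satisfy $y_i=x_is$ for $i\notin S$.

An automorphism of a chain *oscillates* if the set of points it moves up and the set of points it moves down are both unbounded in both directions. If $(X,Y)$ is an invariant pair of subsets, a critical coefficient $c_i$ preserves $X$ when $\varepsilon_i=-1$, and it preserves $Y$ when $\varepsilon_i=1$.

**Lemma 2.** *Let $(X,Y)$ be an invariant pair of subsets of a $\Gamma$-chain, each order-isomorphic to $\mathbb Q$. Suppose that every critical coefficient oscillates on the corresponding set. Then, for each $z\in X$, there are an isomorphism $f\colon\overline X\to\overline Y$ of the Dedekind completions and an $f$-loop with $x_1=z$. The same holds for $z\in Y$ with $y_1=z$.*

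**Proof.** Reading $w$ backwards if necessary, we may assume that $z$ is to be the first entry. We choose pairs successively so that $x_1<\dots<x_n$ and $y_1<\dots<y_n$.

Given the $i$th entry, choose the exit $p$ so large that $p$ and $pc_i$ exceed all points chosen earlier on their respective sides ($X$ or $Y$). If $c_i$ is critical, also require $pc_i>p$. For $i<n$, take $pc_i$ as the next entry. Any isomorphism $f_+\colon\overline X\to\overline Y$ with $x_if_+=y_i$ then satisfies $z\,w(f_+)>z$. Symmetrically, we get $f_-$ with $z\,w(f_-)<z$.

Identify both completions with $\mathbb R$, and put $f_\lambda=(1-\lambda)f_-+\lambda f_+$ for $0\le\lambda\le1$. These are increasing homeomorphisms, and $z\,w(f_\lambda)$ depends continuously on $\lambda$. So it equals $z$ for some $\lambda$. ∎

### Colours

Fix a countable group $H$. A *coloured chain* is a nonempty countable chain without endpoints, equipped with a map $\kappa$ to $H$ such that every colour occurs between any two points.

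An isomorphism $f$ of such chains has *degree* $h\in H$ if $\kappa(xf)=\kappa(x)h$ for all $x$. By Cantor's back-and-forth argument, there is an isomorphism of any given degree between any two coloured chains. An automorphism of nontrivial degree has no fixed points.

A *coloured action* $(\Omega,\Gamma)$ is an action of a countable group $\Gamma$ on a coloured chain $\Omega$ by automorphisms that have degrees. It need not be faithful. An *extension* of it is a coloured action $(\Omega',\Gamma')$ with $\Omega\subseteq\Omega'$ and $\Gamma\subseteq\Gamma'$ that induces the original order, colours and action, and satisfies the following condition.

**(E)** If $g\in\Gamma$ is the identity on a segment $[p,q]$ of $\Omega$, then it is the identity on the segment $[p,q]$ of $\Omega'$.

Being an extension is transitive. The union of an increasing sequence of extensions is an extension of each of them. Any automorphism of $\Omega$ that has a degree can be adjoined by passing to $\Gamma*\mathbb Z$. We do this tacitly whenever we construct such an automorphism.

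A *window* $X$ is a partition $\Omega=X^-\sqcup X\sqcup X^+$ into three consecutive parts, with $X^-$ and $X^+$ nonempty. We denote it by its middle part, which may be empty. An empty window is a *gap* if $X^-$ has no maximum and $X^+$ has no minimum.

In an extension, a window $X$ is *continued* to the set of all points lying above $X^-$ and below $X^+$, and we keep the same letter for it. An equality $Xg=Y$ of windows persists in extensions.

We need two blow-ups of Denjoy type.

**Lemma 3.** *Let $(\Omega,\Gamma)$ be a coloured action.*

**(a)** *There are an extension $(\Omega',\Gamma)$ and a strictly increasing equivariant map $z\mapsto z^*$ from the points and gaps of $\Omega$ to the gaps of $\Omega'$, such that $p\in\Omega$ lies below $z^*$ if and only if $p\le z$.*

**(b)** *For every gap $\xi$, there is an extension obtained by inserting a coloured chain in each gap $\zeta\in\xi\Gamma$, such that every element of nontrivial degree fixing $\zeta$ oscillates on the chain inserted in $\zeta$.*

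**Proof.** Fix a coloured chain $P$, a point $o\in P$ of colour $1$, and a gap $\gamma$ of $P$ above $o$. For any nonempty countable chain $O$ with a map $\kappa\colon O\to H$, order $O\times P$ lexicographically and give $(x,p)$ the colour $\kappa(p)\kappa(x)$. The result is a coloured chain.

(a) Take $\Omega'=\Omega\times P$, with $\Gamma$ acting on the first coordinate, and identify $\Omega$ with $\Omega\times\{o\}$. Send a point $z$ to the gap $(z,\gamma)$, and send a gap to its preimage under the projection. Condition (E) is clear.

(b) Let $\Lambda$ be the stabiliser of $\xi$. Choose a sequence $p_1<p_2<\cdots$ cofinal in the lower part of $\xi$. It defines a point $p$ in a nonprincipal ultrapower of $\Omega$. The orbit $O=p\Lambda$ is a countable chain.

Colour $pg\in O$ by $\deg g$. This is well defined, because an element fixing $p$ fixes some $p_k$ and so has degree $1$. An element of $\Lambda$ that is the identity on a segment around $\xi$ acts trivially on $O$: for each $g\in\Lambda$, the points $p_kg$ eventually lie in this segment.

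Let $\Delta$ be the ordered sum of copies of $O\times P$ indexed by $\mathbb Z$, with the order reversed in the odd copies. Every element of $\Lambda$ of nontrivial degree oscillates on $\Delta$.

Form the induced $\Gamma$-set $\Delta\times_\Lambda\Gamma$, in which $(\delta\lambda,g)=(\delta,\lambda g)$ for $\lambda\in\Lambda$. Insert $\Delta\times\{g\}$ in the gap $\xi g$, and give $(\delta,g)$ the colour $\kappa(\delta)\deg g$. If $g$ is the identity on a segment containing $\xi h$, then $hgh^{-1}$ is the identity on a segment around $\xi$. So $g$ fixes $\Delta\times\{h\}$ pointwise, which proves (E). ∎

## 4. Key lemma

Fix $\tau\in H$ and a coloured action $(\Omega,\Gamma)$. The group $\Gamma$ acts on $H$ by right multiplication by degrees. Call the word (1) *regular* if it has a $\tau$-loop $(u_i,u_i\tau)$ in $H$ such that
$$u_i^{-1}u_j\ \text{ has infinite order whenever }\ i\ne j .$$
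If $w$ is regular and $\deg s=\tau$, then $w_{S,s}$ is regular. A critical coefficient $c_i$ of a regular word has nontrivial degree, because its degree is conjugate to $u_i^{-1}u_{i+1}$.

A regular word of length $n\ge2$ has the following property.

**(D)** There are $d,d'\in\Gamma$ of nontrivial degree such that $xd=x$ and $yd'=y$ for every invariant pair $(x,y)$ in every $\Gamma$-set.

If both signs occur in $w$, take critical coefficients of the two kinds. Suppose instead that all $\varepsilon_i=1$. If all the $c_i$ had the same degree $c$, then $u_1^{-1}u_2=\tau c$ and $(\tau c)^n=1$, contrary to regularity. So some $c_i$ and $c_j$ have different degrees, and we take $d=c_i^{-1}c_j$ and $d'=c_ic_j^{-1}$. The case where all $\varepsilon_i=-1$ is symmetric.

In particular, let $(X,Y)$ be an invariant pair of windows. Each of the sets $X^\pm,X,Y^\pm,Y$ is preserved by an automorphism without fixed points. Hence each is empty or is a coloured chain, and the ends of the windows are gaps.

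An element $r\in\Gamma$ of degree $\tau$ *solves $w$ on $(X,Y)$* if it takes the window $X$ to the window $Y$ and every point of $X$ occurs as $x_1$ in an $r$-loop. Here $x_1$ can be replaced by any $x_i$, since these coordinates are related by fixed elements of $\Gamma$ that preserve $X$.

**Key lemma.** *Let $w$ be a regular word, and let $(X,Y)$ be an invariant pair of windows. Then some extension contains an element $r$ solving $w$ on $(X,Y)$.*

*Suppose, in addition, that $s\in\Gamma$ has degree $\tau$, takes the window $X$ to the window $Y$, and has an $s$-loop with $x_1,\dots,x_n\in X$. Then $r$ can be chosen to agree with $s$ on $[\min x_i,\max x_i]$.*

**Proof.** We use induction on $n$. For $n=1$, take $r=c_1^{-\varepsilon_1}$.

Let $n\ge2$. Reading $w$ backwards if necessary, assume that $\varepsilon_1=1$, so that $w_1=1$. A *block* is an invariant pair $(I,J)$ of nonempty windows together with an element solving $w$ on it.

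**Step 1. A loop extends to a block.** *Given $s$ and a loop as in the second assertion, some extension contains a block $(I,J)$ inside $(X,Y)$ such that $I\supseteq[\min x_i,\max x_i]$ and the solving element agrees with $s$ on this segment.*

Call $(s,[p,q])$ a *partial solution* if $\deg s=\tau$, $Xs=Y$, $[p,q]\subseteq X$, and $w(s)$ is the identity on $[p,q]$. Its *support* is the segment
$$B=\bigl[\min_i p\,w_i(s),\ \max_i q\,w_i(s)\bigr].$$
The loops starting in $[p,q]$ have all their $x_i$ in $B$, so they depend only on $s|_B$. By (E), partial solutions persist in extensions, and so does the agreement of two elements on a segment. The given loop is a partial solution with $p=q$.

Put $b=\max B$. We claim that some extension contains a partial solution $(s',[p,q'])$ with
$$q'\ge q,\qquad s'|_B=s|_B,\qquad q'w_i(s')\ge b\ \text{ for all } i. \tag{2}$$
Keep $b$ fixed and consider the nonempty set $S=\{i:q\,w_i(s)\ge b\}$. It suffices to show that, whenever $|S|<n$, we can enlarge $S$ by increasing $q$ without changing $s$ on the current support.

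Let $m$ and $M$ be the least and the greatest of the points $q\,w_i(s)$ with $i\in S$. Thus $b\le m\le M$, and $M$ is the top of the current support. The pair $(X,Y)$ is invariant for the shorter regular word $w_{S,s}$. By induction, some extension contains an element $r$ that solves $w_{S,s}$ on $(X,Y)$ and agrees with $s$ on $[m,M]$. Put
$$xs'=\begin{cases}xs,&x\le M,\\ xr,&x\ge m.\end{cases}$$
This automorphism has degree $\tau$ and takes $X$ to $Y$.

For every $z\in X$, there is a loop of $w$ with $x_1=z$ in which $y_i=x_ir$ for $i\in S$ and $y_i=x_is$ for $i\notin S$. Its coordinates are $x_i=zg_i$, where the $g_i$ are fixed group elements preserving $X$. For $z=q$, this is the old $s$-loop. Put
$$q'=\min_{i\notin S}\,bg_i^{-1}>q .$$
For $z\in[q,q']$, we have $x_i\ge m$ when $i\in S$, and $x_i\le b\le M$ when $i\notin S$. So these loops are $s'$-loops, and $(s',[p,q'])$ is a partial solution. Its set $S$ is strictly larger. This proves (2).

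Apply (2) and its mirror image alternately. In an increasing sequence of extensions, we obtain partial solutions $(s_k,[p_k,q_k])$ with supports $B_k$ such that $s_{k+1}$ agrees with $s_k$ on $B_k$ and
$$B_k\subseteq[p_{k+1},q_{k+1}]\,w_i(s_{k+1})\subseteq B_{k+1}\qquad\text{for all } i. \tag{3}$$
Pass to the union of these extensions. The maps $s_k|_{B_k}$ combine into an isomorphism $f$ from $I=\bigcup B_k\subseteq X$ onto a convex set $J\subseteq Y$.

By (3), an $f$-loop starts at every point of $I$, and each coordinate $x_i$ of these loops runs over exactly $I$. Hence each $y_i$ runs over exactly $J$, and the pair $(I,J)$ is invariant. By (D), the sets $I^\pm$ and $J^\pm$ are coloured chains. So $f$ extends to an automorphism of degree $\tau$, which gives the required block.

**Step 2. Any point can be included in a block.** *For any invariant pair of windows $(X,Y)$ and any $z\in X$, some extension contains a block $(I,J)$ inside $(X,Y)$ with $z\in I$. Similarly, any $z\in Y$ can be included in $J$.*

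Apply Lemma 3(b) successively at the four ends of the windows $X$ and $Y$. After an end has been treated, a later insertion either puts a new oscillating chain at that end or leaves the earlier one unbounded towards it. So the resulting windows satisfy the hypotheses of Lemma 2, and we obtain a loop in their completions with $x_1=z$.

Lemma 3(a) turns it into a loop $(\xi_i,\eta_i)$ of gaps lying inside $X$ and $Y$, with $\xi_1=z^*$. The correspondence $\xi_i\mapsto\eta_i$ is an order-preserving bijection of finite sets. These gaps, together with the ends of the respective window, cut the chain into finitely many coloured chains. Choosing isomorphisms piece by piece, we get an automorphism $s$ of degree $\tau$ with $Xs=Y$ and $\xi_is=\eta_i$.

Since $z^*d=(zd)^*\ne z^*$, the loop is not constant. Thus $S=\{i:\xi_i=\xi_1\}$ has fewer than $n$ elements. The pair of empty windows $(U,V)=(\xi_1,\eta_1)$ is invariant for $w_{S,s}$. Make $U$ nonempty by Lemma 3(b). By induction, a further extension contains an element $r$ solving $w_{S,s}$ on $(U,V)$.

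Both $r$ and $s$ take $U$ onto $V$. Let $s'$ equal $r$ on $U$ and $s$ elsewhere. An $r$-loop of $w_{S,s}$ in $(U,V)$ extends to a loop of $w$ whose coordinate $x_i$ lies in the continuation of the gap $\xi_i$. For $i\notin S$, this continuation is disjoint from $U$. So we have an $s'$-loop with $x_1\in U$.

Step 1 now gives a block $(I,J)$ with $x_1\in I$. Replacing $d$ by $d^{-1}$ if necessary, assume that $z<zd^{-1}$. Since $x_1$ lies in the continuation of $z^*$, we have $z<x_1<zd^{-1}$, and therefore $x_1d<z<x_1$. The set $I$ is convex and $d$-invariant, so it contains $z$.

For $z\in Y$, use $y_1$ and $d'$ in place of $x_1$ and $d$.

**Step 3. Filling the windows.** We construct an increasing sequence of extensions, each with finitely many blocks inside $(X,Y)$, arranged so that
$$I_1<\dots<I_k,\qquad J_1<\dots<J_k .$$
If a loop is prescribed, start with the block given by Step 1. Otherwise start with no blocks. On passing to an extension, replace the sets $I_j$ and $J_j$ already constructed by their *convex hulls*, not by their continuations. By (E), these are again blocks, with the same solving elements.

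The parts of $X$ and $Y$ between two consecutive blocks form an invariant pair of windows. So do the parts before the first block and the parts after the last. Applying Step 2 to one of these pairs, we can cover any given uncovered point of $X$ or $Y$ while keeping the arrangement of the blocks.

Only countably many points appear at each stage. A diagonal enumeration therefore ensures that, in the union of the extensions, the blocks cover both $X$ and $Y$. Their solving maps combine into an order isomorphism $X\to Y$. Extend it by isomorphisms $X^\pm\to Y^\pm$ of degree $\tau$. The resulting automorphism solves $w$ on $(X,Y)$ and has the prescribed restriction. ∎

## 5. Proof of the main theorem

Regularity is supplied by the following fact, proved in Section 6.

**Subword lemma.** *Let $Q$ be a countable right-orderable group. Suppose that a word (1) over $Q$ has nontrivial critical coefficients and is not a proper power in $Q*\langle t\rangle$. Then, for $i\ne j$, the element $w_i^{-1}w_j$ has infinite order in $(Q*\langle t\rangle)/\langle\!\langle w\rangle\!\rangle$.*

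**Proof of (a).** Choose an unknown $t$ occurring in the cyclically reduced form of $v$, and write $F=F'*\langle t\rangle$. The order of $Q$ extends to $Q*F'$, so we may assume that $t$ is the only unknown. After conjugation, $v$ has the form (1) with nontrivial critical coefficients.

First let $Q$ be countable. Use $H=(Q*\langle t\rangle)/\langle\!\langle v\rangle\!\rangle$ as the group of colours, and let $\tau$ be the image of $t$. The natural map $Q\to H$ makes $Q\times P$ a coloured chain, as in the proof of Lemma 3.

Let $\Omega$ be the ordered sum of three copies of $Q\times P$, with $\Gamma=Q$ acting by right multiplication. Let $X=Y$ be the middle copy. This pair of windows is invariant, and $v$ is regular by the Subword lemma.

By the Key lemma, the action of $Q$ on the continued window $X$ extends to an action of $Q*\langle t\rangle$ in which $v$ acts trivially. Thus $H$ acts on $X$. The action is free, because $\kappa(xh)=\kappa(x)h$. Take the point $x=(1,o)$ of the middle copy and put
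$$h<h'\iff xh<xh' .$$
This is a right order on $H$. Since $xq=(q,o)$ for $q\in Q$, the natural map $Q\to H$ is strictly increasing, as required.

In general, $H$ is the direct limit of the corresponding groups $H_0$ for the countable subgroups $Q_0\subseteq Q$ that contain the coefficients. Take an ultrafilter on the set of these subgroups containing all the sets $\{Q_0:q\in Q_0\}$, $q\in Q$. Then $H$ embeds in the ultraproduct of the right-ordered groups $H_0$, and the resulting map from $Q$ is strictly increasing. This proves (a).

**Proof of (b).** Choose $t$ as above, and conjugate $w$ so that $v$ has the form (1) over $Q*F'$. Let $\pi\colon G*F\to H$ be the natural map, and let $u_i\in H$ be the images of the prefixes $v_i$. They are distinct by the Subword lemma, since any equality between them would already hold over a countable subgroup.

The Fox derivative factors through $Q*F$, and $v=1$ in $H$. Hence
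$$\partial w=\partial(v^k)=k\sum_i\varepsilon_iu_i\ne0 .$$
By (a), the ring $\mathbb Z[H]$ has no zero divisors. The group $A$ is a GR-group by the theorem on nonsingular systems, so Lemma 1 applies. ∎

## 6. Stackings and the Subword lemma

The Subword lemma is an analogue of theorems of Weinbaum [We72] and Howie [How82], and it is close to the results of [CL25] and [GMW26]. Lemma 4 is the relative stacking theorem of Chen and Lodha in the form we need. Their proof also uses blow-ups and the intermediate value theorem. The Euler characteristic count that follows is of the kind used in [DH91], [HW16], [LW17] and [CL25].

Put $L=Q*\langle t\rangle$.

**Lemma 4.** *Under the hypotheses of the Subword lemma, $L$ acts on a chain containing a $t$-loop of $w$ whose coordinates $x_1,\dots,x_n$ are distinct.*

**Proof.** We use induction on $n$, for all $Q$ at once. For $n=1$, a one-point chain will do. For $n\ge2$, it suffices to achieve $x_i\ne x_j$ for one given pair $i\ne j$, because we can then take a lexicographic product of chains.

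Let $X=Y$ be the ordered sum of copies of $Q\times\mathbb Q$ indexed by $\mathbb Z$, with the odd copies reversed. The group $Q$ acts freely on $X$, and its nontrivial elements oscillate. Lemma 2 gives an action of $L$ on $\overline X$ with a $t$-loop such that $x_1\in X$. This loop is not constant. Otherwise, by freeness, there would be no critical coefficients and all coefficients would be equal, making $w$ a proper power.

If $x_i\ne x_j$, we are done. Otherwise put $S=\{k:x_k=x_i\}$, and let $\Lambda$ be the stabiliser of $x_i$ in $L$. It is countable and right-orderable. Replace $t$ by $st$ at the positions in $S$, where $s$ is a new letter. A cyclic permutation of the result has the form
$$w'=\prod_{k\in S}s^{\varepsilon_k}d_k,\qquad d_k\in\Lambda .$$
Each $d_k$ is either a critical coefficient of $w$ or a reduced subword of the cyclic word $w$ containing $t^{\pm1}$. So $d_k\ne1$. Also, $w'$ is not a proper power, because setting $s=1$ turns it into a conjugate of $w$. By induction, $\Lambda*\langle s\rangle$ acts on a chain $\Delta$ with an $s$-loop of $w'$ whose first coordinates are distinct.

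Order $\Delta\times_\Lambda L$ first by the projection $(\delta,g)\mapsto x_ig$ and then within the fibres. Let $s$ act as given on the fibre over $x_i$, and trivially elsewhere. Define a new action of $L$ by keeping the action of $Q$ and letting $t$ act as $st$. The loop of $w'$ extends to a $t$-loop of $w$ for this action, and its $i$th and $j$th first coordinates differ. ∎

**Proof of the Subword lemma.** Fix a loop as in Lemma 4. Call $x_k$ the *height* of the $k$th occurrence of $t$ in $w$. Suppose that $(w_i^{-1}w_j)^m\in\langle\!\langle w\rangle\!\rangle$, where we may assume $m\ge2$. Then $\langle\!\langle w\rangle\!\rangle$ contains every product
$$\omega=\omega_1\cdots\omega_m,\qquad \omega_l\in w_i^{-1}\langle w\rangle w_j .$$
Write each $\omega_l$ as a subword of a power of $w^{\pm1}$. Its letters $t^{\pm1}$ then have heights, and $x_i\omega_l=x_j$.

Among all such products, choose one that has a picture with the fewest relator discs (see [BP92]). The picture lies in a disc with boundary label $\omega$ and contains small discs labelled $w^{\pm1}$. The letters $t^{\pm1}$ are paired by disjoint arcs, and the corner labels of each simply connected region have product $1$. Delete any closed arcs that enclose no relator disc.

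An arc with an end on a relator disc cannot have ends of equal height. Indeed, the heights on one disc are distinct, which leaves two cases.

- If the arc joins two discs at the same position of $w$, the discs have opposite signs and cancel.
- If it joins position $k$ of a disc to a letter of height $x_k$ in $\omega_l$, cut along it. This removes the disc and inserts $w_k^{-1}w^{\pm1}w_k$ at the corresponding place in $\omega_l$. The new $\omega_l$ still lies in $w_i^{-1}\langle w\rangle w_j$.

Both cases contradict minimality.

Now form a graph on the sphere. Shrink each relator disc, and each boundary segment labelled $\omega_l$, to a vertex. Keep the $m$ unlabelled boundary segments between consecutive $\omega_l$ as *ring edges*. Each ring edge has ends of heights $x_j$ and $x_i$. Erase the arcs whose ends have equal heights. They join ring vertices, so this disconnects nothing. Orient every remaining edge from its lower end to its higher end.

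Every vertex has both an incoming and an outgoing edge. At a relator disc, take the arcs at its highest and lowest positions. At a ring vertex, take the two ring edges.

If the graph is disconnected, pass to an innermost component not containing the ring. In either case we have a connected graph in which every face but one contains no relator disc. The corner labels $g_1,\dots,g_r$ of such a face have product $1$ in $L$.

The boundary of such a face cannot be a directed cycle. Each corner is a subpath of the cyclic word $w$, so the fixed loop assigns points $a_k$ and $a_kg_k$ to its beginning and end. The points $a_kg_k$ and $a_{k+1}$ are either the heights of the two ends of the intervening edge or the images of these heights under $t$. A directed boundary would therefore give $a_kg_k<a_{k+1}$ for all $k$ modulo $r$, or the reverse inequality for all $k$. In either case $a_1g_1\cdots g_r\ne a_1$, which is impossible.

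Let the graph have $V$ vertices, $E$ edges and $\Phi$ faces. Each vertex has at least two corners lying between an incoming and an outgoing edge. Each face but one has at least two corners of the other kind. There are $2E$ corners in all, so
$$2E\ge2V+2(\Phi-1).$$
This contradicts Euler's formula $V-E+\Phi=2$. ∎

## References

[AH94] S. A. Adeleke, W. C. Holland, Representation of order automorphisms by words, Forum Math., 6 (1994), 315–321.

[BG09] V. V. Bludov, A. M. W. Glass, Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup, Proc. London Math. Soc., 99 (2009), 585–608.

[BP92] W. A. Bogley, S. J. Pride, Aspherical relative presentations, Proc. Edinburgh Math. Soc., 35 (1992), 1–39.

[B84] S. D. Brodskii, Equations over groups, and groups with one defining relation, Siberian Math. J., 25:2 (1984), 235–251.

[BH72] R. G. Burns, V. W. D. Hale, A note on group rings of certain torsion-free groups, Canad. Math. Bull., 15 (1972), 441–445.

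[CL25] L. Chen, Y. Lodha, The Wiegold problem and free products of left-orderable groups, arXiv:2510.26073.

[DNR14] B. Deroin, A. Navas, C. Rivas, Groups, orders, and dynamics, arXiv:1408.5805.

[DH91] A. J. Duncan, J. Howie, The genus problem for one-relator products of locally indicable groups, Math. Z., 208 (1991), 225–237.

[GR62] M. Gerstenhaber, O. S. Rothaus, The solution of sets of equations in groups, Proc. Nat. Acad. Sci. USA, 48:9 (1962), 1531–1533.

[GMW26] A. González, T. Mittal, A. Wood, One-relator products of left-orderable groups, arXiv:2611.33084.

[HW16] J. Helfer, D. T. Wise, Counting cycles in labeled graphs: the nonpositive immersion property for one-relator groups, Int. Math. Res. Not., 2016:9 (2016), 2813–2827.

[How81] J. Howie, On pairs of 2-complexes and systems of equations over groups, J. Reine Angew. Math., 324 (1981), 165–174.

[How82] J. Howie, On locally indicable groups, Math. Z., 180 (1982), 445–461.

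[HL19] J. Hyde, Y. Lodha, Finitely generated infinite simple groups of homeomorphisms of the real line, Invent. Math., 218 (2019), 83–112.

[KM23] A. A. Klyachko, M. A. Mikheenko, Yet another Freiheitssatz: Mating finite groups with locally indicable ones, Glasgow Math. J., 65:2 (2023), 337–344. arXiv:2204.01122.

[KK51] M. Krasner, L. Kaloujnine, Produit complet des groupes de permutations et le problème d'extension de groupes. III, Acta Sci. Math., 14 (1951), 69–82.

[Le62] F. Levin, Solutions of equations over groups, Bull. Amer. Math. Soc., 68:6 (1962), 603–604.

[LW17] L. Louder, H. Wilton, Stackings and the $W$-cycles conjecture, Canad. Math. Bull., 60 (2017), 604–612.

[Mag30] W. Magnus, Über diskontinuierliche Gruppen mit einer definierenden Relation (Der Freiheitssatz), J. Reine Angew. Math., 163 (1930), 141–165.

[NT22] M. Nitsche, A. Thom, Universal solvability of group equations, J. Group Theory, 25:1 (2022), 1–10.

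[OAI26] OpenAI, Nonsingular systems of equations over arbitrary groups, preprint, 5 October 2026, github.com/openai/math.

[P08] V. G. Pestov, Hyperlinear and sofic groups: A brief guide, Bull. Symb. Log., 14:4 (2008), 449–480.

[Sh81] H. Short, Topological methods in group theory: the adjunction problem, Ph.D. thesis, University of Warwick, 1981.

[We72] C. M. Weinbaum, On relators and diagrams for groups with one defining relation, Illinois J. Math., 16 (1972), 308–322.
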